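\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dv}{div}

\title{DERIVATION OF BROWNIAN DYNAMICS FOR RIGID BODIES IN A FLUCTUATING FLUID}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study rigid bodies of arbitrary smooth shape moving, with no-slip boundary conditions, in a three dimensional container of viscous incompressible fluid. The fluid is driven by the Landau--Lifshitz random stress, which is white in space and time, and both the bodies and the fluid have inertia. For the unsteady Stokes equations we prove, without any regularization, that this free boundary problem has a global energy solution, unique in law, in which the bodies never touch. We then send the relaxation times of the bodies and of the fluid to zero and obtain Brownian dynamics with exact hydrodynamic interactions, including the thermal drift. The rate is optimal up to an arbitrarily small loss, and it is uniform as long as the ratio of fluid density to body density is bounded. For homogeneous spheres the limit is the Ermak--McCammon equation. For other bodies there can be an additional drift, which we compute. The results extend to the Navier--Stokes equations with a Wick ordered convective term, cut off at a wavenumber which may diverge.
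\end{abstract}

\section{Introduction}

A colloidal particle is kept in motion by the thermal fluctuations of the liquid around it, and the same liquid couples it to other particles and to the walls. Two descriptions of such a system are in common use.

In \emph{Brownian dynamics} the liquid is eliminated. For spheres with centres $q$, subject to a force $F$ at unit temperature, one solves the It\^o equation \cite{EM}
\begin{equation}\label{e:EM}
dq=\big(M(q)F(q)+\nabla\cdot M(q)\big)\,dt+\sqrt{2M(q)}\,dB .
\end{equation}
The mobility matrix $M$ is computed from the steady Stokes equations, and $\nabla\cdot M$ is called the thermal drift. See \cite{DBD} for bodies of general shape.

In \emph{fluctuating hydrodynamics} \cite{LL} the liquid is retained, and the only source of randomness is a stress inside it. Choose units in which the viscosity, the thermal energy and the size of the bodies are $1$. If convection is neglected, the fluid velocity satisfies
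\begin{equation}\label{e:LL}
\eps^2\delta\,\partial_tv=\dv\Sigma,\qquad \dv v=0,\qquad
\Sigma=\nabla v+\nabla v^T-pI-\dot W-\dot W^T,
\end{equation}
where $\dot W$ is a matrix of independent space-time white noises. The fluid sticks to the bodies, which obey Newton's laws under the traction of $\Sigma$. The density of the bodies is of order $\eps^2$ and that of the fluid is $\eps^2\delta$. These two numbers are also the relaxation times of the bodies and of the fluid.

The usual justification of \eqref{e:EM} starts from the Langevin equation
\[
\eps^2\ddot q=F-M^{-1}\dot q+\sqrt{2M^{-1}}\,\dot B ,
\]
whose limit as $\eps\to0$ is known rigorously \cite{HMVW,BHVW}. This equation presupposes that the fluid relaxes much faster than the bodies, that is, $\delta\ll1$. For a particle in a liquid $\delta$ is of order one, the friction has memory, and the Langevin equation does not hold \cite{HML,Hinch}. One must then eliminate both fast variables together, starting from \eqref{e:LL}.

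Two difficulties arise. At each instant $v$ is a white noise in space, so it has infinite energy and no boundary values. Moreover, its domain is moved by the solution, and this motion cannot be frozen, because the thermal drift is a quadratic effect of it.

Our purpose is to carry out this derivation. We show that the coupled problem is well posed for every $\eps>0$. For homogeneous spheres we then show that the centres stay within $O(\eps^{1-\sigma})$ of a solution of \eqref{e:EM}, for every $\sigma>0$ and uniformly for bounded $\delta$. For general bodies the same holds for positions and orientations, with $F$ replaced by $F+\Gamma$. The force $\Gamma$ is explicit and depends on the ratio $\delta$ of the two relaxation times. We also treat convection, with a cutoff at wavenumber $\Lambda\ll(\eps^2\delta)^{-1}$.

Hauge and Martin-L\"of \cite{HML} analysed one body with the boundary condition linearized about a fixed position. Formal derivations of the diffusion limit with fluid inertia are due to Hinch \cite{Hinch} and Roux \cite{Roux}. Kramer and Majda \cite{KM} and Tabak and Atzberger \cite{TA} applied formal singular perturbation theory to models in which a smooth coupling kernel replaces the no-slip condition. The existence theory for stochastic fluid--structure interaction \cite{BR,BMM,TC} concerns spatially regular noise and function-valued velocities. To our knowledge, neither well-posedness nor the limit has been proved for the problem considered here.

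We use energy solutions, as introduced in \cite{GoJ,GJ}, and follow \cite{GP} in deducing uniqueness from the Kolmogorov equation. The new difficulty is that the Hilbert space of the fluid, its Gaussian measure and the domain of the Stokes operator all move with the bodies. The final comparison with the limit, by an integration by parts with remainder controlled in $L^p$ and Gronwall's lemma, is as in \cite{PS}.

Section~\ref{s:model} contains the model and the theorems, and section~\ref{s:prelim} the preliminary estimates. Well-posedness is proved in section~\ref{s:wp} and convergence in section~\ref{s:conv}. Section~\ref{s:appl} treats two examples and section~\ref{s:concl} concludes. One technical lemma is proved in the appendix.

\section{The Model and the Main Results}\label{s:model}

\subsection{The Model}

Let $\Omega\subset\R^3$ be a bounded smooth domain. The bodies $B_1,\dots,B_N$ are closures of bounded smooth domains. Each carries a mass density bounded above and below by positive constants. A configuration $x\in SE(3)^N$ places them at $B_i(x)=x_iB_i$. Let $\Q$ be the open set, assumed nonempty, on which the $B_i(x)$ are disjoint and contained in $\Omega$. We write $\Omega_x$ for the fluid region and $dx$ for Haar measure, normalized to be a probability on $\Q$.

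Fix a basis of the rigid velocity fields on $\R^3$. Letting each basis field move each body gives $m=6N$ vector fields $D_1,\dots,D_m$ on $\Q$, which are divergence free for $dx$. If a field $v$ is rigid on every body, $V(v)\in\R^m$ denotes its coordinates there. Repeated indices $j,k$ are summed from $1$ to $m$.

Let $\rho_x$ equal the density of the bodies on $\bigcup B_i(x)$ and $\delta\in(0,\delta_0]$ on $\Omega_x$, where $\delta_0$ is arbitrary and fixed. Define
\begin{gather*}
H_x=\{v\in L^2(\Omega;\R^3):\ \dv v=0,\ v\cdot n|_{\partial\Omega}=0,\ v\text{ rigid on each }B_i(x)\},\\
H^1_x=H_x\cap W^{1,2}_0(\Omega),\qquad (v,w)_x=\int\rho_x\,v\cdot w,\qquad a(v,w)=\int\nabla v:\nabla w .
\end{gather*}
Fields are extended by zero outside $\Omega$. Uniformly in $x$ and $\delta$,
\begin{equation}\label{e:poinc}
|V(v)|^2\le C(v,v)_x,\qquad (v,v)_x\le C\,a(v,v).
\end{equation}

A \emph{test field} is a map $x\mapsto\phi(x)\in H^1_x$ such that $V(\phi(x))$ is smooth in $x$, and $\phi(x)(y)$ is smooth in $(x,y)$ for $y\in\overline{\Omega_x}$. Test fields form a separable Fr\'echet space $\cS$, under locally uniform convergence of all these derivatives. We write $D_j\phi$ for the derivative at fixed $y$. Since $\phi$ is continuous across the moving boundaries, this is a derivative in $L^2$. It lies in $H_x$, and $V(D_j\phi)=D_jV(\phi)$. Integration by parts in $\Omega_x$ gives $A\phi\in H_x$ such that $a(v,\phi)=(v,A\phi)_x$ for all $v\in H^1_x$.

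Put $v=u/\eps$ in \eqref{e:LL}, test against $\phi(x_t)$, and add Newton's laws tested against the rigid motions $\phi|_{B_i}$. The tractions cancel, and the transport theorem gives
\begin{subequations}\label{e:main}
\begin{align}
dx&=\eps^{-1}V_j(u)D_j\,dt,\label{e:x}\\
\eps\,d(u,\phi)_x&=\Big[-\eps^{-1}(u,A\phi)_x+V_j(u)(u,D_j\phi)_x+b(u,\phi)+F\cdot V(\phi)\Big]dt\notag\\
&\qquad+\langle\nabla\phi+\nabla\phi^T,dW\rangle .\label{e:u}
\end{align}
\end{subequations}
Here $W$ is a cylindrical Wiener process on $L^2(\Omega;\R^{3\times3})$. The applied forces and torques $F:\Q\to\R^m$ are bounded and locally Lipschitz, and need not be conservative. The no-slip condition is encoded in $A$.

For the Stokes equations \eqref{e:LL}, $b$ is the boundary term of the transport theorem:
\begin{equation}\label{e:b0}
b(u,\phi)=-\delta\sum_i\int_{\partial B_i(x)}(u\cdot\phi)\,u\cdot n=-\delta\sum_i\int_{B_i(x)}(\omega_i\times u)\cdot\phi .
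\end{equation}
In this formula $u$ is the rigid velocity of the body, $\omega_i$ its angular velocity and $n$ its outer normal. We label this case by $\Lambda=0$.

For the Navier--Stokes equations, $b$ would be $\delta\int u\otimes u:\nabla\phi$, which has no meaning for white noise. Given $\Lambda\ge1$, let $u_\Lambda$ be the convolution of $u$ with a fixed smooth, compactly supported mollifier at scale $1/\Lambda$. We then take
\begin{equation}\label{e:bL}
b(u,\phi)=\ :\!\delta\int_{\R^3}(u_\Lambda\otimes u_\Lambda)\cdot\nabla\phi_\Lambda\!:\ ,
\end{equation}
where the colons denote the centring defined next.

Let $\gamma_x$ be the standard Gaussian measure of $H_x$, realized on distributions, and let $\E_x$ be its expectation. Set $\pi=dx\,\gamma_x(du)$ and $:\!f\!:\ =f-\E_xf$. For $g\in H_x$ the pairing $(u,g)_x$ is a Gaussian random variable. By \eqref{e:poinc}, so is $V(u)$. Thus every term in \eqref{e:main} is defined $\pi$-almost everywhere.

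Define the force $\Gamma:\Q\to\R^m$ by
\begin{equation}\label{e:Gamma}
\Gamma(x)\cdot V(\phi)=\E_x\,b(u,\phi).
\end{equation}
It vanishes for $\Lambda\ge1$. For $\Lambda=0$ it is linear in the covariance of $V(u)$. This covariance is $(\mathsf m+\delta\,\mathsf m_a)^{-1}$, where $\mathsf m(x)$ is the inertia matrix and $\mathsf m_a(x)\ge0$ is the added mass matrix of potential flow. Hence $\Gamma$ is bounded and locally Lipschitz, uniformly in $\delta$.

Let $\cC$ be the algebra of polynomials in finitely many variables $(u,\phi)_x$, $\phi\in\cS$, with coefficients in $C_c^\infty(\Q)$. For $f\in\cC$, the gradient $\nabla_uf$ with respect to $(\cdot,\cdot)_x$ takes values in $H_x^1$. Write $\|\cdot\|$ for the norm of $L^2(\pi)$. Let $\cH_1$ be the closure of $\cC$ for
\[
\|f\|_1^2=\|f\|^2+\int a(\nabla_uf,\nabla_uf)\,d\pi ,
\]
and let $\cH_{-1}\supset L^2(\pi)$ be its dual.

\begin{definition}
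An \emph{energy solution} is a progressively measurable process $\xi_t=(x_t,u_t)$, $t\ge0$, on a filtered probability space carrying $W$, with the following properties. The path $x$ is continuous in $\Q$. For some $C$, all $t$ and all $f\in L^2(\pi)$,
\begin{equation}\label{e:energy}
\E|f(\xi_t)|\le Ce^{Ct}\|f\|,\qquad \E\Big|\int_0^tf(\xi_s)\,ds\Big|\le Ce^{Ct}\|f\|_{-1}.
\end{equation}
For each $\phi\in\cS$, the process $(u_t,\phi(x_t))_{x_t}$ has a continuous version, and \eqref{e:main} holds.
\end{definition}

The initial law is $h_0\pi$ with $h_0\in L^2(\pi)$. We put $K=\|h_0\|\ge1$.

\subsection{Statement of the Results}

\begin{theorem}\label{t:wp}
Let $\eps>0$ and $\Lambda\in\{0\}\cup[1,\infty)$. There is an energy solution of \eqref{e:main} with initial law $h_0\pi$. It is unique in law and Markov. In particular, the bodies never touch each other or the wall. If $F+\Gamma=-D\Phi$ with $\Phi$ smooth and bounded, the Gibbs measure proportional to $e^{-\Phi}\pi$ is invariant.
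\end{theorem}

To describe the limit, let $w_j(x)\in H^1_x$ be the steady Stokes flow produced by a unit force or torque:
\[
a(v,w_j)=V_j(v)\qquad\text{for all }v\in H_x^1 .
\]
Elliptic regularity for the Stokes system \cite{Galdi}, after a smooth change of variables to a fixed domain, gives $w_j\in\cS$. The mobility matrix $M_{jk}=a(w_j,w_k)=V_j(w_k)$ is smooth, positive definite and independent of the densities. It is bounded, by \eqref{e:poinc} and the formula
\begin{equation}\label{e:M}
\zeta\cdot M\zeta=\sup\{(\zeta\cdot V(v))^2:\ v\in H^1_x,\ a(v,v)\le1\}.
\end{equation}
Given a Brownian motion $B$ in $\R^m$, let $X$ be the diffusion on $\Q$ such that, for all smooth $f$,
\begin{equation}\label{e:limit}
\begin{gathered}
df(X)=\cL f(X)\,dt+Df(X)\cdot\sqrt{2M(X)}\,dB,\\
\cL f=D_j(M_{jk}D_kf)+(F+\Gamma)\cdot MDf .
\end{gathered}
\end{equation}
It exists for all time, by Lemma~\ref{l:lub}. Distances are measured in $SE(3)^N\subset\R^{12N}$.

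\begin{theorem}\label{t:conv}
Assume that $\eps\le1$ and $\eps^2\delta\Lambda\le1$, and let $(x,u)$ be the energy solution. There is a Brownian motion $B$ on the same probability space for which the solution of \eqref{e:limit} with $X_0=x_0$ has the following property. Let $\cK\subset\Q$ be compact, and let $\tau$ be the first time that $x$ or $X$ leaves $\cK$. Then, for all $T,\sigma>0$ and $p\ge2$,
\[
\Big(\E\sup_{t\le T\wedge\tau}|x_t-X_t|^p\Big)^{1/p}\le CK^\sigma\Big(\eps^{1-\sigma}+\eps\sqrt{\delta\Lambda}\Big).
\]
The constant $C$ does not depend on $\eps$, $\delta$, $\Lambda$ or $h_0$.
\end{theorem}

\begin{corollary}\label{c:conv}
Let $\eps\to0$, with $\delta$, $\Lambda$ and $h_0$ allowed to vary. Assume that the laws of $x_0$ are tight in $\Q$, that $K$ is bounded by a power of $1/\eps$, and that $K^\sigma\eps^2\delta\Lambda\to0$ for some $\sigma>0$. Then $\sup_{t\le T}|x_t-X_t|\to0$ in probability.
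\end{corollary}

\subsection{Remarks on the Theorems}

The exponent $1$ cannot be improved, whatever the coupling. When $K$ is bounded, \eqref{e:x} and \eqref{e:transfer} below give $\E|x_t-x_0|\le Ct/\eps$, whereas $|X_t-X_0|$ is of order $\sqrt t$. At $t=c\eps^2$, with $c$ small, the two paths therefore differ by a multiple of $\eps$.

The weak dependence on $K$ allows initial data far from equilibrium. For example, $x_0$ may be confined to a ball whose radius is any power of $\eps$.

For a particle of one micron in water, $\eps^2$ is about $4\cdot10^{-6}$. A cutoff at one nanometre has $\Lambda=10^3$, so $\eps^2\delta\Lambda$ is small even when convection is retained down to molecular scales. The centring in \eqref{e:bL} is part of the definition of that model; it makes $\pi$ invariant when $F=0$. For $\Lambda=0$ nothing is cut off or subtracted.

We now outline the method. Testing \eqref{e:u} against the flows $w_j$ turns the singular viscous term into the velocity of the bodies. The mean of the quadratic terms then gives the thermal drift and $\Gamma$, and their fluctuations average out. These fluctuations are estimated by time reversal, in a Galerkin scheme designed to preserve $\pi$. The same estimate, combined with a lubrication inequality, excludes contact.

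For uniqueness we must compare functions on $H_x$ for nearby $x$. The usual change of variables preserves the no-slip condition but not the Gaussian measure. In the appendix we correct it so that it preserves both.

\section{Preliminary Results}\label{s:prelim}

\subsection{Moving Frames}

Fix $\bar x\in\Q$. For $x$ near $\bar x$, choose diffeomorphisms $\Xi_x$ of $\Omega$, smooth in $x$, with $\Xi_{\bar x}=\mathrm{id}$. We require that $\Xi_x$ equal the identity near $\partial\Omega$ and the rigid motion $x_i\bar x_i^{-1}$ near $B_i(\bar x)$. The Piola transform
\[
J_xv=\Big(\frac{\nabla\Xi_x\,v}{\det\nabla\Xi_x}\Big)\circ\Xi_x^{-1}
\]
maps $H_{\bar x}$ onto $H_x$ and $H^1_{\bar x}$ onto $H^1_x$.

Let $L^2_\sigma$ be the usual solenoidal space of $\Omega_{\bar x}$. Extending the rigid velocities to smooth, compactly supported solenoidal fields gives an $m$-dimensional space $E$ with
\begin{equation}\label{e:split}
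H_{\bar x}=L^2_\sigma\oplus E,\qquad H^1_{\bar x}=\big(L^2_\sigma\cap W_0^{1,2}(\Omega_{\bar x})\big)\oplus E .
\end{equation}
Smooth fields $\psi\in H^1_{\bar x}$ are therefore dense in both spaces. For such $\psi$, the field $J_x\psi$, cut off in $x$, is a test field.

For $\phi,\psi\in\cS$, write $(\phi,\psi)_x$ as $\delta\int_\Omega\phi\cdot\psi$ plus integrals over the bodies, and differentiate. If $D_j$ moves the body $B_i$ with the rigid field $r_j$, the result is
\begin{equation}\label{e:leib}
D_j(\phi,\psi)_x=(D_j\phi,\psi)_x+(\phi,D_j\psi)_x+\int_{B_i(x)}(\rho_x-\delta)\,r_j\cdot\nabla(\phi\cdot\psi).
\end{equation}
A rigid field satisfies $\phi\cdot\nabla|\phi|^2=0$. Hence
\begin{equation}\label{e:cons}
V_j(\phi)\,D_j(\phi,\phi)_x=2V_j(\phi)\,(\phi,D_j\phi)_x .
\end{equation}

\begin{lemma}\label{l:frame}
There are $\phi_1,\phi_2,\ldots\in\cS$ which form an orthonormal basis of $H_x$ for every $x$, and whose finite combinations with coefficients in $C^\infty(\Q)$ are dense in $\cS$.
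\end{lemma}

\begin{proof}
Let $O$ be a compact neighbourhood of $\bar x$ on which $J_x$ is defined. The $n$-tuples which are linearly independent at every point of $O$ form an open subset of $\cS^n$. We show by induction that it is dense.

Let $\psi_1,\dots,\psi_{n-1}$ be independent on $O$, and let $\psi_n\in\cS$. Using $J_x$, choose test fields $\eta_1,\dots,\eta_{m+n}$ which are independent on $O$. Consider the $c\in\R^{m+n}$ for which $\psi_n+\sum c_i\eta_i$ belongs to the span of $\psi_1,\dots,\psi_{n-1}$ at some point of $O$. They lie in a locally Lipschitz image of $O\times\R^{n-1}$, which is a null set. This proves density.

By Baire's theorem, a generic sequence in $\cS$ is dense and is linearly independent at every $x\in\Q$. Apply the Gram--Schmidt procedure to such a sequence.
\end{proof}

\subsection{The Equilibrium Measure}

It\^o's formula shows that the generator of \eqref{e:main} on $\cC$ is
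\[
Lf=\eps^{-2}Sf+\eps^{-1}Gf+\eps^{-1}(F+\Gamma)\cdot V(\nabla_uf).
\]
Here $S$ is the Ornstein--Uhlenbeck operator with $-\E_x[gSf]=\E_x\,a(\nabla_ug,\nabla_uf)$. The operator $G$ obeys the chain rule, with
\[
Gc=V(u)\cdot Dc\quad\text{for }c=c(x),\qquad G(u,\phi)_x=V_j(u)(u,D_j\phi)_x\,+:\!b(u,\phi)\!:\,.
\]
Since $\E_x[V_j(u)(u,g)_x]=V_j(g)$ for $g\in H_x$, we have
\begin{equation}\label{e:mean}
\E_x\big[V_j(u)(u,D_j\phi)_x\big]=D_jV_j(\phi).
\end{equation}

Put $z_l=(u,\phi_l)_x$. Under $\pi$ these variables are standard Gaussian, independent of each other and of $x$. We identify the state space with $\Q\times\R^{\mathbb N}$ and set $u^n=\sum_{l\le n}z_l\phi_l$. For $l\le n$ let
\[
q_l=V_j(u^n)(u^n,D_j\phi_l)_x+\tilde b(u^n,\phi_l),
\]
where $\tilde b$ is \eqref{e:b0}, or \eqref{e:bL} without the centring. Take $\theta_n\in C_c^\infty(\Q;[0,1])$ equal to $1$ on any given compact set for large $n$. In the coordinates $(x,z)$ define the vector field
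\[
G_n=\theta_nV_j(u^n)D_j+\sum_{l\le n}\Big[\theta_n(q_l-\E_xq_l)+D_j\big(\theta_nV_j(\phi_l)\big)\Big]\partial_{z_l}.
\]

\begin{lemma}\label{l:G}
The field $G_n$ is divergence free for $\pi$, and $|G_n|u^n|_x^2|\le C_n|u^n|_x$, where $|v|_x^2=(v,v)_x$. As $n\to\infty$, $G_nz_l\to Gz_l$ and $G_nc\to Gc$ in $L^2(\pi)$, locally in $x$. The operator $G$ is antisymmetric on $\cC$. If $f\in\cC$, $\chi\in C_c^\infty(\Q)$, and $\beta$ is smooth and bounded with bounded derivative, then
\begin{equation}\label{e:renorm}
\int\chi\,\beta(f)\,Gf\,d\pi=-\int\beta(f)\,D\chi\cdot V(\nabla_uf)\,d\pi .
\end{equation}
\end{lemma}

\begin{proof}
For fixed $z$, the test field $u^n$ has constant norm. Also $\tilde b(v,v)=0$ in both cases. So \eqref{e:cons} gives $z\cdot q=0$, and the bound on $G_n|u^n|_x^2$ follows.

Since $q$ is a quadratic form in $z$, $\Delta_zq=2\E_xq$. Applying $\Delta_z$ to $z\cdot q=0$ gives $\dv_zq+z\cdot\E_xq=0$. Thus the Gaussian divergence $\dv_zq-z\cdot(q-\E_xq)$ of $q-\E_xq$ vanishes. The first term of $G_n$ has divergence $\sum_lz_lD_j(\theta_nV_j(\phi_l))$, and the last term has the opposite Gaussian divergence.

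The variable $q_l-\E_xq_l$ is the conditional expectation of $:\!Gz_l\!:$ given $(x,z_1,\dots,z_n)$. Likewise $V(u^n)$ is that of $V(u)$. Together with \eqref{e:mean}, this proves the convergence.

It follows that $\int Gg\,d\pi=0$ when $g$ is a smooth function of $x$ and finitely many $z_l$, compactly supported in $x$, with first derivatives of polynomial growth. By Lemma~\ref{l:frame}, the $z_l$ may be replaced by arbitrary variables $(u,\phi)_x$. Taking $g$ to be a product gives antisymmetry. Taking $g=\chi\int_0^f\beta$, and integrating by parts under $\gamma_x$, gives \eqref{e:renorm}.
\end{proof}

\subsection{Estimates on the Fast Terms}

For $f$ with $\E_xf=0$, put
\[
[f]_x=\sup\{\E_x[fg]:\ g\in\cC,\ \E_x\,a(\nabla_ug,\nabla_ug)\le1\}.
\]

\begin{lemma}\label{l:fast}
We have $[f]_x^2\le C\,\E_xf^2$ and $[\zeta\cdot V(u)]_x^2\le\zeta\cdot M\zeta$. For $\Lambda\ge1$,
\[
[b(u,\phi)]_x^2\le C\delta\Lambda\,a(\phi,\phi).
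\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{e:poinc} and the Gaussian Poincar\'e inequality. The second follows from \eqref{e:M} and $\E_x[gV(u)]=\E_xV(\nabla_ug)$.

For the third we may assume that $g$ lies in the second Wiener chaos. Let $\kappa(y,y')$ be its symmetric kernel, and $\kappa_\Lambda$ its mollification in both variables. Then
\[
\E_x\,a(\nabla_ug,\nabla_ug)=4\iint|\nabla_y\kappa|^2\rho_x(y')\,dy\,dy'\ge c\,\delta\,\|\nabla_y\kappa\|_{L^2}^2,
\]
and $\E_x[b(u,\phi)g]=2\delta\int\kappa_\Lambda(y,y)\cdot\nabla\phi_\Lambda(y)\,dy$. Let $\hat\eta$ be the Fourier transform of the mollifier. By Plancherel and Cauchy--Schwarz, the last expression is at most
\begin{align*}
&C\delta\iint|\hat\kappa(p,p')|\,|\hat\eta(p/\Lambda)|\,|\widehat{\nabla\phi}(p+p')|\,dp\,dp'\\
&\qquad\le C\delta\,\|\nabla_y\kappa\|_{L^2}\|\nabla\phi\|_{L^2}\Big(\int_{\R^3}\frac{|\hat\eta(p/\Lambda)|^2}{|p|^2}\,dp\Big)^{1/2}.
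\end{align*}
The final integral equals $C\Lambda$.
\end{proof}

\subsection{Estimates Near Contact}

\begin{lemma}\label{l:lub}
There is a locally Lipschitz $\Psi:\Q\to[0,\infty)$ with compact sublevel sets such that $\int D\Psi\cdot MD\Psi\,dx<\infty$. There are $\chi_n\in C_c^\infty(\Q;[0,1])$ with
\begin{equation}\label{e:cap}
\chi_n\to1\ \text{pointwise},\qquad\int D\chi_n\cdot MD\chi_n\,dx\to0 .
\end{equation}
The diffusion $X$ never leaves $\Q$. Up to time $T$ it stays in a compact set with probability arbitrarily close to $1$, uniformly in $\delta$ and over tight families of initial laws.
\end{lemma}

\begin{proof}
Consider two solids, each of which is a body or $\R^3\setminus\Omega$. Their distance $h(x)$ is Lipschitz. We first show that, wherever it is differentiable,
\begin{equation}\label{e:lub}
Dh\cdot MDh\le Ch .
\end{equation}
This is a form of Starovoitov's inequality \cite{Star}. We include the proof, for which we may assume $h$ small.

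Choose coordinates $(y',y_3)$ in which $0$ and $(0,0,h)$ are nearest points. Let $v\in H^1_x$ agree with the rigid fields $r$ and $r'$ on the lower and upper solid. The distance between the two material points bounds $h$ from above, with equality at $x$. Hence $Dh\cdot V(v)=(r'-r)_3(0)$.

The solids contain tangent balls of a fixed radius $r_0$. So for a fixed $\ell$ and all $s\le2\sqrt h$, the cylinder $Z_s=\{|y'|<s,\ |y_3|<\ell h\}$ has its bottom in the lower solid and its top in the upper one. The solenoidal field $v-r$ vanishes on the bottom. Its flux through the top is the area of the top times $(r'-r)_3(0)$. This is balanced by the lateral flux.

Integrate the balance over $\sqrt h\le s\le2\sqrt h$, and put $Z=Z_{2\sqrt h}$. Since $|Z|\le Ch^2$, Cauchy--Schwarz and Poincar\'e's inequality in $y_3$ give
\[
h^{3/2}|Dh\cdot V(v)|\le C\int_Z|v-r|\le Ch^2\|\partial_3(v-r)\|_{L^2(Z)}\le Ch^2a(v,v)^{1/2}.
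\]
Now \eqref{e:M} yields \eqref{e:lub}.

Next, $\{x\in\Q:h<s\}$ has measure at most $Cs$. To see this, fix all variables except the translation $y$ of a body in the pair. That body is a union of balls of radius $r_0$. So where $h>0$ we have $h=d(y)-r_0$, with $d$ the distance to some set. Test the inequality $\Delta d\le2/d$ against a fixed spatial cutoff times $g(d)$, where $g$ is the tent function with support $[r_0/2,r_0+s]$ and $g(r_0)=s$. As $|\nabla d|=1$, this gives the bound.

Let $\Psi=\sum\log\log(C_0/h)$, summed over all pairs, with $C_0$ large. By \eqref{e:lub}, the shell $h\asymp2^{-n}$ contributes $O(n^{-2})$ to the energy of each summand. This proves the first assertion. Smoothing $(1-\Psi/n)_+$ gives \eqref{e:cap}.

A Dirichlet form admitting cutoffs as in \eqref{e:cap} is recurrent, hence conservative \cite[Section 1.6]{FOT}. So when $F+\Gamma=0$, $X$ does not explode from almost any starting point. Survival probabilities are continuous in the starting point, by interior parabolic regularity. Thus there is no explosion from any point, and Dini's theorem gives locally uniform containment. Girsanov's theorem extends this to general $F$, because $(F+\Gamma)\cdot M(F+\Gamma)$ is uniformly bounded.
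\end{proof}

\section{Existence and Uniqueness}\label{s:wp}

\subsection{Construction of the Solution}

\begin{proposition}\label{p:eq}
For $F=-\Gamma$ there is a stationary energy solution with marginal law $\pi$. Denote its law by $\PP^{\rm eq}$. If $f\in L^2(\pi)$ and $\E_xf=0$, then
\begin{equation}\label{e:ito}
\Big\|\sup_{t\le T}\Big|\int_0^tf(\xi_s)\,ds\Big|\Big\|_{L^p(\PP^{\rm eq})}\le C_p\,\eps\sqrt T\Big(\int[f]_x^p\,dx\Big)^{1/p}
\end{equation}
for $p=2$. If $f$ has degree at most two in $u$, this holds for every $p\ge2$.
\end{proposition}

\begin{proof}
Let $S_n$ be the Ornstein--Uhlenbeck operator in $z_1,\dots,z_n$ with diffusion matrix $a(\phi_l,\phi_{l'})$. Start the diffusion $\xi^n$ with generator $\eps^{-2}S_n+\eps^{-1}G_n$ from $\pi$, keeping the coordinates $z_l$, $l>n$, fixed. The coefficients are smooth, and $x$ moves only inside the support of $\theta_n$. By Lemma~\ref{l:G}, there is no explosion for either sign of $G_n$, the process is stationary, and its time reversal has generator $\eps^{-2}S_n-\eps^{-1}G_n$.

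Let $f_n$ be the conditional expectation of $f$ given $(x,z_1,\dots,z_n)$, and solve $-S_ng=f_n$ for each $x$. Then
\[
\E_x\,a(\nabla_ug,\nabla_ug)=\E_x[fg],\qquad\text{so}\qquad \E_x\,a(\nabla_ug,\nabla_ug)\le[f]_x^2 .
\]
Suppose first that $f_n$ is a polynomial in $z$ with coefficients in $C_c^\infty(\Q)$. As in \cite{GJ}, add It\^o's formulae for $g$ along the process and along its reversal. This gives
\[
2\eps^{-2}\int_0^tf_n(\xi^n_s)\,ds=N_t+\widehat N_T-\widehat N_{T-t},
\]
where $N$ and $\widehat N$ are martingales whose brackets grow at rate $2\eps^{-2}a(\nabla_ug,\nabla_ug)$. The Burkholder--Davis--Gundy inequality gives \eqref{e:ito} with $f_n(\xi^n)$ on the left. For $p>2$ we also use the equivalence of Gaussian moments in degree two. The smoothness assumption is removed by approximation at fixed $n$.

Apply this bound to $f=\theta_nD\Psi\cdot V(u)$. Lemmas~\ref{l:fast} and~\ref{l:lub} give
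\[
\E\sup_{t\le T}|\Psi(x^n_t)-\Psi(x^n_0)|^2\le CT .
\]
So $x^n$ stays in a compact subset of $\Q$ with high probability, uniformly in $n$. On such a set, the drift of each coordinate is bounded in $L^2(\pi)$ and its diffusion coefficient is bounded. Hence $\xi^n$ is tight in $C([0,\infty);\Q\times\R^{\mathbb N})$. Let $\xi$ be a limit point.

All these processes have marginal $\pi$, and bounded continuous functions are dense in $L^2(\pi)$. Therefore $\int_0^\cdot g_n(\xi^n)\,ds$ converges in law to $\int_0^\cdot g(\xi)\,ds$, jointly with $\xi^n$, whenever $g_n\to g$ in $L^2(\pi)$ locally in $x$. This proves \eqref{e:ito}. Splitting $f=\E_xf\,+:\!f\!:$ and using the Poincar\'e inequality gives \eqref{e:energy}.

The same observation identifies the drifts, by Lemma~\ref{l:G} and because $a(u^n,\phi_l)\to(u,A\phi_l)_x$. Thus \eqref{e:main} holds for $\phi=\phi_l$, with local martingales whose brackets grow at rate
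\[
2a(\phi_l,\phi_{l'})=\langle\nabla\phi_l+\nabla\phi_l^T,\nabla\phi_{l'}+\nabla\phi_{l'}^T\rangle .
\]
The martingale representation theorem \cite[Section 8.2]{DZ} supplies $W$ on an extension of the probability space. By the product rule, \eqref{e:u} holds for $c(x)\phi_l$. By Lemma~\ref{l:frame}, it holds on $\cS$.
\end{proof}

For general $F$, put $w=(F+\Gamma)_jw_j$, so that $(F+\Gamma)\cdot V(\phi)=a(w,\phi)$. The force is then obtained by giving $W$ the drift $\frac12(\nabla w+\nabla w^T)$, which is uniformly bounded in $L^2(\Omega)$. Multiply $\PP^{\rm eq}$ by $h_0(\xi_0)$ and by the corresponding Girsanov density. The resulting law $\PP$ solves \eqref{e:main}, and its density on $[0,T]$ has $L^2(\PP^{\rm eq})$ norm at most $Ke^{CT}$. For any functional $Y$ of the path on $[0,T]$ and any $r\ge1$,
\begin{equation}\label{e:transfer}
\|Y\|_{L^r(\PP)}\le(Ke^{CT})^{1/r}\|Y\|_{L^{2r}(\PP^{\rm eq})},
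\end{equation}
with $C$ independent of $\eps$, $\delta$ and $\Lambda$. In particular \eqref{e:energy} holds, so $\PP$ is an energy solution.

\subsection{Uniqueness}

In this subsection $\eps$, $\delta$ and $\Lambda$ are fixed, and constants may depend on them. For $h\in\cH_1$ we say that $Gh\in\cH_{-1}$ if the functional $f\mapsto-\int h\,Gf\,d\pi$ on $\cC$ is bounded for $\|\cdot\|_1$.

\begin{proposition}\label{p:skew}
If $h\in\cH_1$ and $Gh\in\cH_{-1}$, then $\langle Gh,h\rangle=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: the local form of $G$.} Take a coordinate neighbourhood $O$ of $\bar x$ and the unitary maps $U_x=J_xK_x$ of Lemma~\ref{l:unitary}. They identify functions of $(x,u)$, $x\in O$, with functions of $x$ valued in the fixed space $L^2(\gamma_{\bar x})$. Since $U_x$ is also an isomorphism of the $H^1$ spaces, the norms $\|\cdot\|_{\pm1}$ are equivalent to those obtained by freezing $a$ at $\bar x$. By \eqref{e:poinc}, on the $n$th Wiener chaos,
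\begin{equation}\label{e:chaos}
(1+n)^{1/2}\|f\|\le C\|f\|_1,\qquad (1+n)^{1/2}\|f\|_{-1}\le C\|f\| .
\end{equation}

We have $D_j(U_x\psi)=U_x(D_j\psi+T_j\psi)$, where
\[
T_j=K_x^{-1}(J_x^{-1}D_jJ_x)K_x+K_x^{-1}D_jK_x .
\]
The operator $J_x^{-1}D_jJ_x$ is a first order differential operator with smooth coefficients. So $T_j$ is a smooth function of $x$ with values in the bounded operators from $H^1_{\bar x}$ to $H_{\bar x}$. By \eqref{e:leib} and unitarity, its symmetric part is bounded on $H_{\bar x}$ and has finite rank. In the new variables,
\[
G=V_jD_j+G',\qquad G'f=V_j\,(u,T_j\nabla_uf)\,+:\!b(U_xu,U_x\,\cdot\,)\!:(\nabla_uf).
\]
Here $V_j$ is multiplication by an element of the first chaos which is smooth in $x$.

The term $(u,T_j\nabla_uf)$ is the Skorokhod divergence of $T_j\nabla_uf$ plus $\operatorname{tr}(T_j\nabla_u^2f)$. On the $n$th chaos the former has norm at most $C\sqrt n\|f\|_1$. The latter involves only the symmetric part of $T_j$, so its norm is at most $Cn\|f\|$.

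The trilinear form defining $b$ is Hilbert--Schmidt and smooth in $x$. For $\Lambda=0$ it has finite rank. For $\Lambda\ge1$ it is an integral, over a bounded set of $y$, of products of the functionals $v\mapsto(U_xv)_\Lambda(y)$ and their $y$-derivatives. These are smooth in $x$, as one sees by changing variables with $\Xi_x$. So this term has norm at most $C(1+n)^{3/2}\|f\|$.

In summary, $V_j$ and $G'$ act separately at each $x$ and change the chaos order by at most three. On the $n$th chaos,
\begin{equation}\label{e:Gb}
\|V_jf\|\le C(1+n)^{1/2}\|f\|,\qquad\|G'f\|\le C(1+n)\|f\|_1 .
\end{equation}
The same bounds hold for the $x$-derivatives of these operators.

\emph{Step 2: approximation.} Suppose that $h$ has compact support in $O$. We claim that there are $f_R\in\cC$ with $f_R\to h$ in $\cH_1$ and $Gf_R\to Gh$ in $\cH_{-1}$.

Call a function regular if it has bounded chaos order and is smooth and compactly supported in $x\in O$, with values in the form domain of $S$ at $\bar x$. Regular functions can be approximated by elements of $\cC$ of bounded order, in the norm $\|f\|_1+\sum\|D_jf\|$. Indeed, it suffices to treat polynomials in variables $(u,\psi)$ with fixed $\psi\in H^1_{\bar x}$. The map $x\mapsto K_x\psi$ can be approximated, in $C^1$ with values in $H^1_{\bar x}$, by finite sums $\sum c_i(x)\psi_i$ with smooth $\psi_i$. And $J_x\psi_i$ is locally a test field.

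By \eqref{e:Gb}, this norm controls $\|Gf\|$. So $Gh$ is given by the formula of Step~1 in the sense of distributions, and it is enough to find regular $f_R$.

Let $I_R$ be mollification in $x$ at scale $1/R$. Let $P_R$ multiply the $n$th chaos by $\vartheta(n/R)$, where $\vartheta$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Set $f_R=P_RI_Rh$. Then $f_R\to h$ in $\cH_1$ and $P_RI_RGh\to Gh$ in $\cH_{-1}$. The difference $Gf_R-P_RI_RGh$ equals
\[
[V_j,P_R]D_jI_Rh+[G',P_R]I_Rh+P_R[G',I_R]h+P_R[V_jD_j,I_R]h .
\]

A commutator with $P_R$ gains a factor $1/R$ and involves only orders $n\asymp R$. The operator $D_jI_R$ costs a factor $R$. By \eqref{e:chaos} and \eqref{e:Gb}, the first two terms have $\cH_{-1}$ norms at most
\[
CR^{-1/2}\cdot R^{-1}R^{1/2}\cdot R\cdot R^{-1/2}\|h\|_1\qquad\text{and}\qquad CR^{-1/2}\cdot R^{-1}R\,\|h\|_1 .
\]
In the third term the commutator gains $1/R$, because $G'$ is Lipschitz in $x$, and only orders $n\le2R+3$ occur. Its norm is at most $CR^{-1}R^{1/2}\|h\|_1$. All three terms are thus $O(R^{-1/2})$. The fourth tends to zero in $L^2(\pi)$ by Friedrichs' commutator lemma, since $V_j$ is smooth in $x$ as an operator from the form domain to $L^2(\gamma_{\bar x})$. This proves the claim.

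\emph{Step 3: removal of the boundary.} For general $h$ and $\chi\in C_c^\infty(\Q)$,
\[
G(\chi h)=\chi Gh+(V\cdot D\chi)h\in\cH_{-1}.
\]
By Step~2 and a partition of unity, there are $f_R\in\cC$ such that $f_R\to h$ and $Gf_R\to Gh$ over a neighbourhood of the support of $\chi$. Passing to the limit in \eqref{e:renorm} and using \eqref{e:M}, we get
\[
|\langle Gh,\chi\beta(h)\rangle|\le\sup|\beta|\,\Big(\int D\chi\cdot MD\chi\,dx\Big)^{1/2}\|h\|_1 .
\]
Take $\chi=\chi_n$ from \eqref{e:cap}. The norm of $\cH_1$ contains no $x$-derivatives, so $\chi_n\beta(h)\to\beta(h)$ in $\cH_1$. Hence $\langle Gh,\beta(h)\rangle=0$. Finally let $\beta$ tend to the identity, with $\beta(0)=0$ and $0\le\beta'\uparrow1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:wp}]
Existence was proved above. For large $\lambda$, the bilinear form of $\lambda-L+\eps^{-1}G$ is bounded and coercive on $\cH_1$, by \eqref{e:poinc}.

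Suppose that $h\in\cH_1$ annihilates $(\lambda-L)\cC$. Then $Gh\in\cH_{-1}$. Let the test function tend to $h$ in $\cH_1$. Proposition~\ref{p:skew} and coercivity give $h=0$. Thus $(\lambda-L)\cC$ is dense in $\cH_{-1}$.

Given $g\in\cC$, choose $f_n\in\cC$ with $(\lambda-L)f_n\to g$ in $\cH_{-1}$. By coercivity and the antisymmetry of $G$, $f_n$ converges in $\cH_1$ to some $f_\lambda$. For any energy solution,
\[
e^{-\lambda t}f_n(\xi_t)+\int_0^te^{-\lambda r}(\lambda-L)f_n(\xi_r)\,dr
\]
is a martingale. Let $n\to\infty$ and then $t\to\infty$, using \eqref{e:energy}. For large $\lambda$ and every bounded $\mathcal F_s$-measurable $Y$, we obtain
\begin{equation}\label{e:lap}
\int_0^\infty e^{-\lambda r}\,\E[Yg(\xi_{s+r})]\,dr=\E[Yf_\lambda(\xi_s)] .
\end{equation}
The integrand is continuous in $r$, and $\cC$ is dense in $L^2(\pi)$. So the joint law of $(Y,\xi_s)$ determines that of $(Y,\xi_{s+r})$. By induction, all finite dimensional distributions are determined. Taking $Y$ with $\E[Y\,|\,\xi_s]=0$ gives the Markov property.

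If $F+\Gamma=-D\Phi$, Lemma~\ref{l:G} and Gaussian integration by parts give $\int Lf_n\,e^{-\Phi}d\pi=0$. Since $e^{-\Phi}\in\cH_1$, we get $\lambda\int f_\lambda e^{-\Phi}d\pi=\int ge^{-\Phi}d\pi$. Invariance follows from \eqref{e:lap}.
\end{proof}

\section{The Thermal Drift and the Proof of Convergence}\label{s:conv}

By uniqueness, the energy solution has the law $\PP$ constructed above. Constants are again independent of $\eps$, $\delta$, $\Lambda$ and $h_0$. Define
\[
dN_j=\langle\nabla w_j(x_t)+\nabla w_j(x_t)^T,dW\rangle,\qquad dB=(2M(x_t))^{-1/2}dN .
\]
By L\'evy's theorem, $B$ is a Brownian motion in $\R^m$.

\begin{lemma}\label{l:drift}
Under the assumptions of Theorem~\ref{t:conv}, every $f\in C_c^\infty(\Q)$ satisfies
\[
f(x_t)=f(x_0)+\int_0^t\cL f(x_s)\,ds+\int_0^tDf(x_s)\cdot\sqrt{2M(x_s)}\,dB_s+R_t,
\]
where
\[
\Big\|\sup_{t\le T}|R_t|\Big\|_{L^p(\PP)}\le CK^\sigma\Big(\eps^{1-\sigma}+\eps\sqrt{\delta\Lambda}\Big).
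\]
\end{lemma}

\begin{proof}
Use the test field $\phi=(D_kf)w_k$, and put $Y=(u,\phi)_x$. Then $V(\phi)=MDf$ and $(u,A\phi)_x=V(u)\cdot Df$. By \eqref{e:x}, the viscous term in \eqref{e:u} is $-df(x)$. By \eqref{e:Gamma} and \eqref{e:mean}, the remaining drift is
\[
D_jV_j(\phi)+(F+\Gamma)\cdot V(\phi)+Q=\cL f+Q,
\]
where $Q=\ :\!V_j(u)(u,D_j\phi)_x+b(u,\phi)\!:$\,. This gives the identity, with
\[
R_t=-\eps(Y_t-Y_0)+\int_0^tQ(\xi_s)\,ds .
\]

We first estimate $R$ under $\PP^{\rm eq}$. By \eqref{e:poinc} and Lemma~\ref{l:fast}, $[Q]_x\le C(1+\sqrt{\delta\Lambda})$. So \eqref{e:ito} gives, for every $r\ge2$,
\begin{equation}\label{e:Q}
\Big\|\sup_{s\le t}\Big|\int_0^sQ\Big|\Big\|_{L^r(\PP^{\rm eq})}\le C_r\,\eps\sqrt t\,\big(1+\sqrt{\delta\Lambda}\big).
\end{equation}
Under $\PP^{\rm eq}$,
\[
dY=\big[-\eps^{-2}V(u)\cdot Df+\eps^{-1}D_jV_j(\phi)+\eps^{-1}Q\big]dt+\eps^{-1}Df\cdot dN .
\]
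The moments of $Y$ and $V(u)$ are bounded by stationarity. Together with \eqref{e:Q} and $\eps^2\delta\Lambda\le1$, this bounds the supremum of $|Y|$ over an interval of length $\eps^2$ in every $L^r$. Summing over $O(\eps^{-2})$ intervals gives
\[
\Big\|\sup_{t\le T}|Y_t|\Big\|_{L^r(\PP^{\rm eq})}\le C_r\,\eps^{-2/r}.
\]
Now apply \eqref{e:transfer} with a sufficiently large exponent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:conv}]
Apply Lemma~\ref{l:drift} to functions $f$ which equal the coordinates of $\R^{12N}$ near $\cK$, and subtract \eqref{e:limit}. The coefficients $\cL f$ and $\sqrt{2M}Df$ are Lipschitz on $\cK$, uniformly in $\delta$. Put $e(t)=\E\sup_{s\le t\wedge\tau}|x_s-X_s|^p$. The Burkholder--Davis--Gundy inequality gives
\[
e(t)\le CK^{\sigma p}\Big(\eps^{1-\sigma}+\eps\sqrt{\delta\Lambda}\Big)^p+C\int_0^te(s)\,ds,\qquad t\le T.
\]
Gronwall's lemma completes the proof.
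\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:conv}]
By Lemma~\ref{l:lub}, there is a compact set $\cK'$ which contains $X$ up to time $T$ with probability as close to $1$ as we wish. Let $\cK$ be a compact neighbourhood of $\cK'$. On that event, $\tau\le T$ forces $|x_\tau-X_\tau|\ge c>0$. By Theorem~\ref{t:conv}, with a small enough $\sigma$, this has probability tending to zero, and the error up to $T\wedge\tau$ tends to zero in probability.
\end{proof}

\section{Applications}\label{s:appl}

\subsection{Suspensions of Homogeneous Spheres}

\begin{proposition}
Let the bodies be homogeneous balls, subject to forces which act at their centres and depend only on the centres. Under the assumptions of Corollary~\ref{c:conv}, the limiting motion of the centres is \eqref{e:EM}, where $M$ is the exact translational mobility matrix of the balls in $\Omega$. It does not depend on the densities.
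\end{proposition}

\begin{proof}
We check that $\Gamma=0$ when $\Lambda=0$. Consider a field which rotates $B_i$ about its centre $q_i$ and vanishes elsewhere. It belongs to $H_x$ and is orthogonal to every field with $\omega_i=0$. So under $\gamma_x$, $\omega_i$ is isotropic and independent of the velocity of $q_i$. Hence $\E_x[\omega_i\times u(y)]$ is a constant multiple of $y-q_i$ on $B_i$. This is orthogonal to all rigid fields, so \eqref{e:b0} has mean zero.

For $f=f(q)$, the vector field $M_{jk}(D_kf)D_j$ consists of translations of the centres and of rotations about them. The angular velocities do not depend on the orientations, so the rotations contribute no divergence. Thus $\cL$ reduces to the generator of \eqref{e:EM}.
\end{proof}

\subsection{A Loaded Sphere}

Take $\Lambda=0$ and one ball $B$ whose centre is displaced by $d\ne0$ from its centre of mass. Let $\mathsf I$ be its inertia tensor about the centre of mass.

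\begin{proposition}
As $\delta\to0$, the resultant of the force $\Gamma$ is
\[
\delta\,|B|\,\big((\operatorname{tr}\mathsf I^{-1})\,d-\mathsf I^{-1}d\big)+O(\delta^2),
\]
locally uniformly in $x$. The leading term is nonzero.
\end{proposition}

\begin{proof}
Take $\phi$ constant on the ball in \eqref{e:b0}. The resultant is
\[
-\delta|B|\,\E_x[\omega\times(v_c+\omega\times d)],
\]
where $v_c$ is the velocity of the centre of mass. Up to errors $O(\delta)$, $\omega$ has covariance $\mathsf I^{-1}$ and is uncorrelated with $v_c$. The formula follows from $\omega\times(\omega\times d)=(\omega\cdot d)\omega-|\omega|^2d$. The matrix $(\operatorname{tr}\mathsf I^{-1})I-\mathsf I^{-1}$ is positive definite.
\end{proof}

The linear equations therefore propel a loaded sphere, at the same order in $\eps$ as the thermal drift. This is a defect of the Stokes approximation in a moving domain. By Theorems~\ref{t:wp} and~\ref{t:conv}, adding the force $-\Gamma$ restores both the Gibbs measure and standard Brownian dynamics, for bodies of any shape.

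\section{Conclusions}\label{s:concl}

We have shown that rigid bodies in a fluctuating Stokes fluid define a Markov process, with no regularization of the noise or of the no-slip condition. We have also derived Brownian dynamics from this process when the bodies and the fluid relax on comparable time scales. The thermal drift is the equilibrium mean of the quadratic term created by the motion of the boundary. The only other correction is the force $\Gamma$.

The method depends on the explicit Gaussian equilibrium, and so on a uniform temperature. For the Navier--Stokes equations we keep a cutoff in the convective term, and we do not treat the regime in which $\eps^2\delta\Lambda$ stays of order one or larger.

\appendix
\section{A Unitary Change of Variables}

\begin{lemma}\label{l:unitary}
For $x$ near $\bar x$ there are operators $K_x$, invertible on both $H_{\bar x}$ and $H^1_{\bar x}$ and smooth in $x$ in both operator norms, such that $U_x=J_xK_x$ is unitary from $H_{\bar x}$ onto $H_x$.
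\end{lemma}

\begin{proof}
Let $A$ be the self-adjoint operator of the form $a$ on $H_{\bar x}$, so that $D(A^{1/2})=H^1_{\bar x}$. A change of variables gives
\[
J_x^*J_x=\Pi g_x,\qquad g_x=\nabla\Xi_x^T\nabla\Xi_x/\det\nabla\Xi_x,
\]
where $\Pi$ is the orthogonal projection onto $H_{\bar x}$.

By the theorem of Fujita and Morimoto \cite{FM}, the interpolation space of order $1/4$ between $L^2_\sigma$ and $L^2_\sigma\cap W^{1,2}_0$ is $L^2_\sigma\cap W^{1/4,2}$. With \eqref{e:split}, this shows that $D(A^{1/8})$ consists of the elements of $H_{\bar x}$ which lie in $W^{1/4,2}(\Omega_{\bar x})$.

The projection $\Pi$ is the Leray projection of $\Omega_{\bar x}$ plus a finite rank projection onto potential flows, which are smooth in $\overline{\Omega_{\bar x}}$. Both preserve $W^{1/4,2}$ regularity, as does multiplication by $g_x$. So $J_x^*J_x$ is a smooth function of $x$ with values in the bounded operators on $D(A^{1/8})$.

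Let $E_i$ be the spectral projection of $A^{1/2}$ for $[2^i,2^{i+1})$. The operators with finite norm
\[
\|Z\|_*=\sum_{l\in\mathbb Z}2^{|l|/8}\sup_i\|E_iZE_{i+l}\|
\]
form a Banach algebra which is closed under adjoints. If $Z$ is symmetric on $H_{\bar x}$ and has norm at most one on $D(A^{1/8})$, then $\|E_iZE_{i+l}\|\le C2^{-|l|/4}$. This is immediate for $l\le0$ and follows by symmetry for $l>0$. Hence $J_x^*J_x$ is smooth in $x$ in this algebra.

For symmetric $Z$, define the triangular part
\[
\Theta Z=\tfrac12\sum_iE_iZE_i+\sum_i\sum_{l>0}E_iZE_{i+l}.
\]
Then $\Theta Z+(\Theta Z)^*=Z$ and $\|\Theta Z\|_*\le\|Z\|_*$. Since $\Theta Z$ never maps a dyadic block to a higher one, its norm on $H^1_{\bar x}$ is also at most $C\|Z\|_*$.

Consider the equation
\[
(I+\Theta Z)^*J_x^*J_x(I+\Theta Z)=I
\]
for symmetric $Z$. It holds at $(x,Z)=(\bar x,0)$, where its derivative in $Z$ is the identity. The implicit function theorem gives a small solution $Z_x$, smooth in $x$. Take $K_x=I+\Theta Z_x$.
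\end{proof}

\begin{thebibliography}{99}

\bibitem{BHVW} J.~Birrell, S.~Hottovy, G.~Volpe, and J.~Wehr. Small mass limit of a Langevin equation on a manifold. \emph{Ann. Henri Poincar\'e}, 18:707--755, 2017.

\bibitem{BR} F.~Brandt and A.~Roy. Strong well-posedness for a stochastic fluid-rigid body system via stochastic maximal regularity. arXiv:2504.14676, 2025.

\bibitem{BMM} D.~Breit, P.~R. Mensah, and T.~C. Moyo. Martingale solutions in stochastic fluid-structure interaction. arXiv:2310.08519, 2023.

\bibitem{DZ} G.~Da Prato and J.~Zabczyk. \emph{Stochastic Equations in Infinite Dimensions}. Cambridge University Press, 1992.

\bibitem{DBD} S.~Delong, F.~Balboa Usabiaga, and A.~Donev. Brownian dynamics of confined rigid bodies. \emph{J. Chem. Phys.}, 143:144107, 2015.

\bibitem{EM} D.~L. Ermak and J.~A. McCammon. Brownian dynamics with hydrodynamic interactions. \emph{J. Chem. Phys.}, 69:1352--1360, 1978.

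\bibitem{FM} H.~Fujita and H.~Morimoto. On fractional powers of the Stokes operator. \emph{Proc. Japan Acad.}, 46:1141--1143, 1970.

\bibitem{FOT} M.~Fukushima, Y.~Oshima, and M.~Takeda. \emph{Dirichlet Forms and Symmetric Markov Processes}. De Gruyter, second edition, 2011.

\bibitem{Galdi} G.~P. Galdi. \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}. Springer, second edition, 2011.

\bibitem{GoJ} P.~Gon\c{c}alves and M.~Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. \emph{Arch. Ration. Mech. Anal.}, 212:597--644, 2014.

\bibitem{GJ} M.~Gubinelli and M.~Jara. Regularization by noise and stochastic Burgers equations. \emph{Stoch. PDE: Anal. Comp.}, 1:325--350, 2013.

\bibitem{GP} M.~Gubinelli and N.~Perkowski. The infinitesimal generator of the stochastic Burgers equation. \emph{Probab. Theory Related Fields}, 178:1067--1124, 2020.

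\bibitem{HML} E.~H. Hauge and A.~Martin-L\"of. Fluctuating hydrodynamics and Brownian motion. \emph{J. Stat. Phys.}, 7:259--281, 1973.

\bibitem{Hinch} E.~J. Hinch. Application of the Langevin equation to fluid suspensions. \emph{J. Fluid Mech.}, 72:499--511, 1975.

\bibitem{HMVW} S.~Hottovy, A.~McDaniel, G.~Volpe, and J.~Wehr. The Smoluchowski--Kramers limit of stochastic differential equations with arbitrary state-dependent friction. \emph{Comm. Math. Phys.}, 336:1259--1283, 2015.

\bibitem{KM} P.~R. Kramer and A.~J. Majda. Stochastic mode reduction for the immersed boundary method. \emph{SIAM J. Appl. Math.}, 64:369--400, 2004.

\bibitem{LL} L.~D. Landau and E.~M. Lifshitz. \emph{Fluid Mechanics}. Pergamon Press, 1959.

\bibitem{PS} G.~A. Pavliotis and A.~M. Stuart. Analysis of white noise limits for stochastic systems with two fast relaxation times. \emph{Multiscale Model. Simul.}, 4:1--35, 2005.

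\bibitem{Roux} J.-N. Roux. Brownian particles at different times scales: a new derivation of the Smoluchowski equation. \emph{Physica A}, 188:526--552, 1992.

\bibitem{Star} V.~N. Starovoitov. Behavior of a rigid body in an incompressible viscous fluid near a boundary. In \emph{Free Boundary Problems}, Internat. Ser. Numer. Math. 147, pages 313--327. Birkh\"auser, 2004.

\bibitem{TA} G.~Tabak and P.~J. Atzberger. Stochastic reductions for inertial fluid-structure interactions subject to thermal fluctuations. \emph{SIAM J. Appl. Math.}, 75:1884--1914, 2015.

\bibitem{TC} K.~Tawri and S.~\v{C}ani\'c. Existence of martingale solutions to a nonlinearly coupled stochastic fluid-structure interaction problem. arXiv:2310.03961, 2023.

\end{thebibliography}
\end{document}
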